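\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prob}[Thm]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\mass}{\mathfrak m}
\newcommand{\ov}{\overline}
\newcommand{\rad}{q_{\mathrm{rad}}}
\newcommand{\mus}{\mu_{\mathrm s}}
\newcommand{\musi}{\mu_{\mathrm{si}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Stationary phase for Krein systems]{Stationary phase for Krein systems, and modified scattering and soliton resolution for the cubic Schr\"odinger equation in $L^2(\R)$}
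\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a stationary phase theorem for Krein systems and their $SU(2)$ counterpart, assuming only that the coefficient is square integrable. It describes the long-time behavior of the cubic nonlinear Schr\"odinger equation on the line for arbitrary data in $L^2(\R)$. In the defocusing case, every solution is asymptotic in $L^2(\R)$ to a dispersive wave. Its amplitude is given by the scattering data, and its phase correction by a solution to the Krein system. In the focusing case, we find the radiation and the limiting velocity distribution for all data, and prove soliton resolution for a dense $G_\delta$ set of data. The classical logarithmic phase law holds over every bounded range of $\log t$, but its global form fails for generic defocusing data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

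Let $q\in L^2(\R)$ and $\kappa\in\{1,-1\}$, and consider the system
\begin{equation}\label{krein}
m_1'=izm_1+qm_2,\qquad m_2'=\kappa\ov q\,m_1 .
\end{equation}
For $\kappa=1$ this is the Krein system with coefficient $A=-\ov q$ (see \cite{Alexis,DenKrein}). For $z\in\C^+$, let $m(x,z)$ be the solution that tends to $(0,1)^\intercal$ as $x\to-\infty$, and put $a(z)=m_2(+\infty,z)$. The following properties are established in Sections \ref{basics} and \ref{apriori}.
\begin{enumerate}[label=(\roman*)]
\item The function $a^{-\kappa}$ is analytic and bounded by $1$ in $\C^+$. Set
\[
\nu(\lambda)=\tfrac1\pi\log|a(\lambda)|,\qquad \rho(\lambda)=\sqrt{|\nu(\lambda)|/2},\qquad\lambda\in\R .
\]
If $z_j=\xi_j+i\eta_j$ are the zeros of $a$ in $\C^+$, and $\musi$ is the measure of the singular inner factor, then
\[
\kappa\log|a(z)|=\int\frac{\Im z}{|\lambda-z|^2}\big(2\rho^2d\lambda+d\musi\big)+\sum_j\log\Big|\frac{z-\ov{z_j}}{z-z_j}\Big| .
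\]
\item Define $\mus=\musi+\sum_j2\eta_j\delta_{\xi_j}$ and $\mu=2\rho^2d\lambda+\mus$. Then $\mu(\R)=\|q\|_2^2$. If $\kappa=1$, then $\mus=0$.
\item There is a function $b$ on $\R$ with $|a|^2-\kappa|b|^2=1$, such that $(a,b)$ depends continuously on $q$ in the sense of convergence in measure. For $q\in L^1\cap L^2$ it is $b(\lambda)=\lim_{x\to+\infty}e^{-i\lambda x}m_1(x,\lambda)$.
\end{enumerate}
The pair $(a,b)$ is the \emph{scattering data}, or nonlinear Fourier transform, of $q$. For instance, when $q$ is small, $b$ is to first order the Fourier transform $\widehat q$. See \cite{TT,AT} for background.

A recurring theme in this subject is to control solutions of \eqref{krein} uniformly in $x$ when the spectral data are rough. The Steklov problem asks for uniform $L^p$ bounds. It was solved for $A_2$ weights by Alexis \cite{Alexis}, following the work \cite{AAD} on the unit circle. The nonlinear Carleson problem asks for pointwise control. See \cite{Pol,Pol2} on the modulus of the solutions, and \cite{Den1,Den2} for examples where their argument diverges. One of the main reasons to want uniform control is that \eqref{krein} linearizes the cubic Schr\"odinger equation
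\begin{equation}\label{nls}
iq_t+q_{xx}=2\kappa|q|^2q,\qquad q(0,\cdot)=q_0\in L^2(\R),
\end{equation}
which is \emph{defocusing} for $\kappa=1$ and \emph{focusing} for $\kappa=-1$. This equation is globally well posed in $L^2(\R)$ \cite{Tsu}. Along the flow, $a$ is constant and $b$ is multiplied by $e^{-it\lambda^2}$ \cite{ZS}. From now on $a,b,\nu,\rho,\mu$ refer to $q_0$. We write
\[
q(t,x)=\frac{e^{ix^2/4t}}{\sqrt t}\,F_t\Big(\frac{x}{2t}\Big),\qquad\text{so that}\qquad 2\|F_t\|_2^2=\|q_0\|_2^2 .
\]
For the linear equation, stationary phase shows that $F_t$ converges in $L^2(\R)$ for every $q_0\in L^2(\R)$. This leads to the following question.

\begin{Prob}[Nonlinear stationary phase in $L^2$]\label{prob}
How does $F_t$ behave as $t\to+\infty$, if we know only that $q_0\in L^2(\R)$?
\end{Prob}

For smooth, rapidly decaying data without solitons, Zakharov and Manakov \cite{ZM} found that
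\begin{equation}\label{classical}
F_t(\xi)=\alpha(\xi)\,t^{-2i\kappa|\alpha(\xi)|^2}+o(1),\qquad |\alpha|=\rho .
\end{equation}
Building on work of Its \cite{Its}, Deift and Zhou \cite{DZ} proved this for defocusing data with $q_0,q_0',xq_0\in L^2$. Their proof uses uniform $L^p$ bounds of Steklov type \cite{DZp}. Do \cite{Do} treated more general oscillating phases. Cuccagna and Pelinovsky \cite{CP} allowed $\langle x\rangle^sq_0\in L^2$ with $s>1/2$. Borghese, Jenkins and McLaughlin \cite{BJM} proved soliton resolution for generic focusing data in the class of \cite{DZ}. Hayashi and Naumkin \cite{HN} treated small data in weighted spaces without using integrability. All of these results require spatial decay of $q_0$, or regularity of $b$.

For general $L^2$ data, the results known to us are bounds rather than asymptotics. They include the global Strichartz and bilinear estimates of Ifrim and Tataru \cite{IT}, and the control of Sobolev norms that Bessonov and Denisov \cite{BD} obtained from Krein systems. In this class $b$ is only measurable, and the spectrum may have an embedded singular part. Moreover, the scattering data need not determine the potential \cite{VY,TT}.

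Our main theorem answers Problem \ref{prob} for both signs and all data. Weak convergence of measures is tested on bounded continuous functions.

\begin{Thm}\label{main}
Let $\kappa=\pm1$ and $q_0\in L^2(\R)$. There are functions $h_t$, $t>0$, with $|h_t|=\rho$, for which the following hold as $t\to+\infty$.
\begin{enumerate}[label=(\alph*)]
\item\label{ma} We have $2|F_t|^2d\xi\to\mu$ and $2|F_t-h_t|^2d\xi\to\mus$ weakly. In particular,
\[
\|q(t)-\rad(t)\|_2^2\to\mus(\R),\qquad\text{where }\ \rad(t,x)=t^{-1/2}e^{ix^2/4t}h_t(x/2t).
\]
\item\label{mb} For every $s\in\R$ and $\tau\geq1$,
\begin{align}
\|h_t(\cdot+s/\sqrt t)-h_t\|_2&\to0,\label{slow}\\
\|h_{\tau t}-\tau^{-i\nu}h_t\|_2&\to0.\label{loglaw}
\end{align}
\item\label{mc} Let $\kappa=1$, and let $P_t(\xi)=m_2(2t\xi,\xi+i/\sqrt t)$ be the solution to the Krein system with potential $q(t,\cdot)$. There is a function $W$, with $|W|=\rho$ and $W(\xi)$ determined by $(a(\xi),b(\xi))$, such that $\|h_t-W\,\ov{P_t}/P_t\|_2\to0$.
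\end{enumerate}
\end{Thm}

\begin{Cor}[Modified scattering in $L^2$]\label{cor}
Let $\kappa=1$, or let $\kappa=-1$ and suppose that $a$ is outer. Then, in $L^2(\R)$,
\[
q(t)=\rad(t)+o(1),\qquad \widehat q(t,\lambda)=2\sqrt{i\pi}\,e^{-it\lambda^2}h_t(\lambda)+o(1).
\]
In particular, $|\widehat q(t,\cdot)|^2\to\kappa\log|a|^2$ in $L^1(\R)$.
\end{Cor}

\begin{proof}
Here $\mus=0$, which gives the first formula. The function $e^{it\lambda^2}\widehat{\rad}/(2\sqrt{i\pi})$ is obtained from $h_t$ by applying the Fourier multiplier $e^{-ik^2/4t}$. Integrating the square of \eqref{slow} over $s\in[0,1]$ gives $\int|\widehat{h_t}|^2\min(1,k^2/t)\,dk\to0$. So the multiplier changes $h_t$ by $o(1)$.
\end{proof}

In the focusing case the zeros of $a$ produce solitons, and there may be infinitely many of them.

\begin{Thm}[Soliton resolution in $L^2$]\label{solitons}
Let $\kappa=-1$. Suppose that $\musi=0$, and that the zeros $z_j$ are simple and have distinct real parts. Then there are real functions $\theta_j(t)$ and bounded real functions $x_j(t)$ such that the solitons
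\[
S_j(t,x)=\eta_je^{i\xi_jx+i\theta_j(t)}\sech\big(\eta_j(x-2\xi_jt-x_j(t))\big)
\]
satisfy, for every finite set $J$ of indices,
\[
\lim_{t\to+\infty}\Big\|q(t)-\rad(t)-\sum_{j\in J}S_j(t)\Big\|_2^2=2\sum_{j\notin J}\eta_j .
\]
The hypotheses hold for all $q_0$ in a dense $G_\delta$ subset of $L^2(\R)$.
\end{Thm}

Since $\sum\eta_j<\infty$, the right side tends to $0$ as $J$ exhausts the indices.

By \eqref{loglaw}, the phase follows the law \eqref{classical} over any bounded range of $\log t$. Theorem \ref{main} is sharp, in the sense that the global law fails.

\begin{Prop}\label{sharp}
Let $\kappa=1$. The data $q_0$ for which $F_t=\alpha\,t^{-2i|\alpha|^2}+o(1)$ in $L^2(\R)$, for some $\alpha\in L^2(\R)$, form a meager subset of $L^2(\R)$.
\end{Prop}

Our method deforms no contours. We zoom in at scale $t^{-1/2}$ around a typical frequency, where the scattering data are nearly constant. A uniform $H^2$ bound, which plays the role of a Steklov estimate at $p=2$, gives compactness. Liouville's theorem then identifies every weak limit, up to a phase, with the parabolic cylinder model of \cite{Its}. The weak limits already account for all of the absolutely continuous part of $\mu$, and this upgrades weak convergence to strong convergence.

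Rescaling at a Lebesgue point is an idea from the study of bulk universality \cite{ALS,ELS}. The basic theory in Sections \ref{basics} and \ref{apriori} is close to \cite{SW,TT,DenKrein,AMT}, and we prove what we need. Proposition \ref{sharp} uses distant small bumps, in the spirit of \cite{Den1}.

\subsection{Remaining questions}
Theorem \ref{main} gives the mass and the velocities of the part of a focusing solution that corresponds to $\musi$, but not its shape. The rogue waves of infinite order in \cite{BLM} suggest what may happen there. We also do not know the weakest decay of $q_0$ that implies \eqref{classical}. Finally, one may ask whether Muckenhoupt conditions as in \cite{Alexis} give convergence in stronger norms.

\subsection{Organization of the paper}
Section \ref{basics} sets up the theory and Section \ref{apriori} contains the a priori estimates. Section \ref{local} proves the local limit theorem on which the rest depends. Theorem \ref{main} is proved in Sections \ref{radiation} and \ref{phase}, Theorem \ref{solitons} in Section \ref{sol}, and Proposition \ref{sharp} in Section \ref{failure}. The model solution is constructed in Appendix \ref{app}.

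\subsection{Notation}
We write $\widehat q(\lambda)=\int q(x)e^{-i\lambda x}dx$, $\sigma_3=\diag(1,-1)$ and $e_2=(0,1)^\intercal$. The Hardy spaces of the half-planes $\C^\pm$ are $H^2(\C^\pm)$. Convergence \emph{in measure} on $\R$ refers to the Poisson measure $d\PP=d\lambda/\pi(1+\lambda^2)$. For a $2\times2$ matrix function $X$ we put
\[
X^\#(z)=\Sigma\,\ov{X(\ov z)}\,\Sigma^{-1},\qquad\Sigma=\begin{pmatrix}0&1\\\kappa&0\end{pmatrix},
\]
where the bar acts on each entry. This operation is multiplicative.

\section{Basics of Krein systems on the line}\label{basics}

A vector $m$ solves \eqref{krein} if and only if $\psi=e^{-izx/2}m$ solves
\begin{equation}\label{zs}
\psi'=U\psi,\qquad U=\frac{iz}2\sigma_3+N,\qquad N=\begin{pmatrix}0&q\\\kappa\ov q&0\end{pmatrix}.
\end{equation}
Let $\eta=\Im z>0$. The solution $m$ is determined by
\[
m_1(x)=\int_{-\infty}^xe^{iz(x-y)}q(y)m_2(y)\,dy,\qquad m_2(x)=1+\kappa\int_{-\infty}^x\ov q\,m_1\,dy .
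\]
This is a Volterra equation for $m_2$. Its kernel is dominated by $|q(y)|\int_y^\infty|q(y')|e^{-\eta(y'-y)}dy'$, which has integral at most $\|q\|_2^2/\eta$. By iteration, $m$ exists, is analytic in $z$, and depends continuously on $q\in L^2$, uniformly in $x$ and locally uniformly in $z$. We also get $m_1(\pm\infty)=0$ and
\begin{equation}\label{volterra}
|m_2(x,z)-1|\leq\exp\Big(\frac1\eta\int_{-\infty}^x|q|^2\Big)-1,\qquad \lim_{\eta\to\infty}\eta\big(a(i\eta)-1\big)=\kappa\|q\|_2^2 .
\end{equation}
Differentiation gives
\begin{equation}\label{mono}
|m_2|^2-\kappa|m_1|^2=1+2\kappa\eta\int_{-\infty}^x|m_1|^2 .
\end{equation}

Similarly, there is a solution $e^{izx/2}n$ of \eqref{zs} with $n(+\infty)=(1,0)^\intercal$. If $\tilde m$ corresponds to the potential $q(-x)$, then $n(x,z)$ is the complex conjugate of $(\tilde m_2,-\kappa\tilde m_1)^\intercal$ at $(-x,-\ov z)$. So statements about $m$ have mirror images for $n$, and reflecting $q$ reflects $\mu$. By \eqref{mono},
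\begin{equation}\label{bounds}
\begin{aligned}
&|m|\leq1,\quad|n|\leq1&&\text{if }\kappa=-1,\\
&|m_2|^2-|m_1|^2\geq1,\quad|n_1|^2-|n_2|^2\geq1&&\text{if }\kappa=1 .
\end{aligned}
\end{equation}
Let $M=(n,m)$ be the matrix with these columns. The Wronskian is constant, so $\det M=a$. Note that $m_2(x,\cdot)$ and $n_1(x,\cdot)$ are the $a$-functions of $q1_{(-\infty,x)}$ and $q1_{(x,\infty)}$, respectively. By \eqref{bounds}, the entries of $M$ have nontangential boundary values almost everywhere.

For an analytic function $\cB$ with $|\cB|\leq1$ in $\C^+$, define
\[
\mass(\cB)=\sup_{\eta>0}\frac1\pi\int-\log|\cB(\lambda+i\eta)|\,d\lambda .
\]
By Fatou's lemma, $\mass$ is lower semicontinuous under locally uniform convergence. Suppose that $\cB\not\equiv0$ has no exponential factor, which is the case when $\mass(\cB)<\infty$. By the canonical factorization \cite[Chapter II]{Gar}, $-\log|\cB|$ is the sum of a Poisson integral $\int\frac{\Im z}{|\lambda-z|^2}d\beta_\cB$ and the Green potential of the zeros $w_j$. Hence
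\begin{equation}\label{lines}
\frac1\pi\int-\log|\cB(\lambda+i\eta)|\,d\lambda=\beta_\cB(\R)+2\sum_j\min(\eta,\Im w_j),
\end{equation}
and
\[
\mass(\cB)=\beta_\cB(\R)+2\sum_j\Im w_j=\lim_{\eta\to\infty}-\eta\log|\cB(i\eta)| .
\]
If this is finite, the Green potential tends to $0$ in $L^1(d\lambda)$ as $\eta\to0$. In that case $\beta_\cB$ is the weak limit of $-\frac1\pi\log|\cB(\lambda+i\eta)|\,d\lambda$. Taking $\cB=a^{-\kappa}$ and using \eqref{volterra}, we obtain property (i) and the trace formula
\begin{equation}\label{trace}
\mu(\R)=\mass(a^{-\kappa})=\|q\|_2^2 .
\end{equation}

We use two standard facts about \eqref{nls}. First, the flow conserves the $L^2$ norm, preserves the Schwartz class, and is continuous from $L^2$ to $C([0,T];L^2)$ for every $T$ \cite{Tsu,FT}. Second, for Schwartz solutions and $\Im z\geq0$, the matrix
\[
\Psi(t,x,z)=M(t,x,z)\,e^{i(zx-z^2t)\sigma_3/2}
\]
solves the compatible Lax pair \cite{ZS,FT}
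\begin{equation}\label{lax}
\Psi_x=U\Psi,\qquad\Psi_t=V\Psi,\qquad V=-zU+i\sigma_3\big(N_x-\kappa|q|^2\big).
\end{equation}
Here $M(t,x,z)$ corresponds to the potential $q(t,\cdot)$. Both $U$ and $V$ are traceless and invariant under $\#$.

\section{A priori estimates and boundary values}\label{apriori}

We begin with an observation for $\kappa=1$ and real $\lambda$. The transfer matrix of \eqref{zs} across a bounded interval $I$ lies in $SU(1,1)$. Both it and its inverse have norm $e^{d_I}$, where $\cosh d_I=|a_I|$ and $a_I$ is the $a$-function of $q1_I$. Since $a_I$ is entire, $1/a_I$ is outer. Jensen's inequality and \eqref{volterra} give
\begin{equation}\label{dist}
\log\cosh\int d_I\,d\PP\leq\int\log|a_I|\,d\PP=\log|a_I(i)|\leq\int_I|q|^2 .
\end{equation}
For $\kappa=-1$ these transfer matrices are unitary.

\begin{Lem}\label{boundary}
If $q_k\to q$ in $L^2$, then for each $x$ the boundary values of the corresponding matrices $M(x,\cdot)$ converge in measure. Almost everywhere on $\R$,
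\begin{equation}\label{unit}
|m_2|^2-\kappa|m_1|^2=|n_1|^2-\kappa|n_2|^2=1,
\end{equation}
and $b:=e^{-i\lambda x}(m_1\ov{n_1}-\kappa m_2\ov{n_2})$ does not depend on $x$.
\end{Lem}

\begin{proof}
For potentials in $L^1\cap L^2$, the matrix $M$ is continuous up to $\R$, and the last two claims are Wronskian identities. So it is enough to prove the convergence of $m$ when $q_k\in L^1\cap L^2$. The remaining claims then follow by approximation.

Put $v=m$ if $\kappa=-1$, and $v=(m_1,1)^\intercal/m_2$ if $\kappa=1$. Then $v$ is analytic and $|v|\leq1$, so
\[
\int|v(-R,\lambda)-e_2|^2d\PP\leq2|1-v_2(-R,i)| .
\]
By \eqref{volterra}, $m(-R,\cdot\,;q_k)\to e_2$ in measure as $R\to\infty$, uniformly in $k$. Write $m(x;q_k)=X_{k,R}\,m(-R;q_k)$, where $X_{k,R}$ is the transfer matrix of \eqref{krein}. By \eqref{dist}, these matrices are bounded in measure, uniformly in $k$ and $R$. For fixed $R$, they converge uniformly on $\R$ as $k\to\infty$. Hence $m(x,\cdot\,;q_k)$ is Cauchy in measure. It follows that $v(x,\cdot\,;q_k)$ converges in $L^2(\PP)$. By the Poisson formula, its limit is the boundary value of $v(x,\cdot\,;q)$.
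\end{proof}

By \eqref{unit} and direct multiplication, $\adj(M)M^\#=J$ on $\R$, where $J$ is defined below. Therefore $|a|^2-\kappa|b|^2=1$ and
\begin{equation}\label{jump}
aM^\#=MJ,\qquad J=\begin{pmatrix}1&-be^{i\lambda x}\\\kappa\ov be^{-i\lambda x}&1\end{pmatrix}.
\end{equation}

\begin{Lem}\label{outer}
If $\kappa=1$, then $\mus=0$.
\end{Lem}

\begin{proof}
By \eqref{bounds}, $a$ has no zeros. For $R<R'$, submultiplicativity of norms gives
\[
|d_{[-R',R']}-d_{[-R,R]}|\leq d_{[-R',-R]}+d_{[R,R']}.
\]
By \eqref{dist}, and because $\log\cosh$ is Lipschitz, $\log|a_{[-R,R]}|$ is Cauchy in $L^1(\PP)$. Its limit is $\log|a|$ by Lemma \ref{boundary}. Thus $\int\log|a|\,d\PP=\log|a(i)|$, which forces $\musi=0$.
\end{proof}

The next bound supplies all the compactness we need. Put $\widetilde M=M$ if $\kappa=-1$, and $\widetilde M=M/a$ if $\kappa=1$.

\begin{Lem}\label{hardy}
The norm of $\widetilde M(x,z)/(z+i)$ in $H^2(\C^+)$ is bounded in terms of $|a(i)|$ and $\int_x^{x+1}|q|$.
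\end{Lem}

\begin{proof}
For $\kappa=-1$ this follows from \eqref{bounds}. For $\kappa=1$, let $f_-=m_1/m_2$ and $f_+=n_2/n_1$. Then $a=n_1m_2(1-f_+f_-)$, and \eqref{bounds} gives
\[
\Big|\frac{m_2}a\Big|^2\leq\frac{1-|f_+|^2}{|1-f_+f_-|^2}\leq\Re\frac{1+f_+f_-}{1-f_+f_-}=:u .
\]
The other three entries of $\widetilde M$ obey the same bound. So their squared moduli have the harmonic majorant $u$, and it suffices to bound $u(i)$. We have
\[
u(i)\leq\frac4{1-|f_-(i)|^2}\leq4|m_2(x,i)|^2 .
\]
At $z=i$, \eqref{mono} gives $2\int_\R|m_1|^2\leq|a(i)|^2$ and $|m_2|^2\leq|a(i)|^2+|m_1|^2$. Hence $|m(x',i)|^2\leq2|a(i)|^2$ at some point $x'\in[x,x+1]$. Gronwall's inequality now bounds $m(x,i)$.
\end{proof}

Finally, we transfer the consequences of \eqref{lax} to $L^2$ solutions. For fixed $z\in\C^+$, set
\[
g=m_2^{-2\kappa},\qquad f=m_1^2m_2^{-2\kappa-2}.
\]
By \eqref{bounds}, $|g|\leq1$ and $|f|\leq1$.

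\begin{Lem}\label{flow}
Let $q$ solve \eqref{nls}.
\begin{enumerate}[label=(\alph*)]
\item The scattering data of $q(t,\cdot)$ are $(a,be^{-it\lambda^2})$.
\item If $z\in\C^+$ and $a(z)=0$, then $m(t,x,z)=\gamma e^{i(zx-z^2t)}n(t,x,z)$ for a constant $\gamma\neq0$.
\item For every smooth, compactly supported $\chi$ on $[t_0,t_1]\times\R$,
\begin{equation}\label{weak}
\int g\chi\,dx\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\int\Big[g(\chi_t+2z\chi_x-i\chi_{xx})+i\chi\big((4+2\kappa)\ov q^{\,2}f-4|q|^2g\big)\Big]dx\,dt .
\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
First let $q$ be a Schwartz solution. By \eqref{lax}, $\det\Psi$ is independent of $(t,x)$, and so is $\adj(\Psi)\Psi^\#$ for real $z$. This gives (a). A linear relation between the columns of $\Psi$ persists in $(t,x)$, which gives (b). The second row of \eqref{lax} reads
\[
\partial_tm_2=-\kappa(z\ov q+i\ov q_x)m_1+i\kappa|q|^2m_2 .
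\]
Combining this with \eqref{krein}, we get
\begin{equation}\label{m2eq}
(\partial_t+2z\partial_x+i\partial_x^2)\,m_2=2i\kappa|q|^2m_2 .
\end{equation}
Now \eqref{weak} follows from the chain rule and $\partial_xm_2=\kappa\ov qm_1$.

In general, approximate $q_0$ by Schwartz functions. Part (a) passes to the limit by Lemma \ref{boundary}. Parts (b) and (c) pass to the limit by the continuity of $m$ and $n$ in $q$, together with Hurwitz's theorem for (b).
\end{proof}

\section{Nearly constant scattering data force a self-similar potential}\label{local}

In this section the spatial variable is $y$ and the spectral variable is $\zeta$, written $s$ when it is real. We prove the following lemma in Appendix \ref{app}.

\begin{Lem}[The model]\label{model}
Let $a_0\neq0$ and $b_0$ be constants with $|a_0|^2-\kappa|b_0|^2=1$. Put $\nu=\frac1\pi\log|a_0|$, $\rho=\sqrt{|\nu|/2}$ and
\[
Q^\circ(\tau,y)=\rho\,\tau^{-1/2-i\nu}e^{iy^2/4\tau},\qquad\tau>0 .
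\]
There is a smooth matrix $M^\circ(\tau,y,\zeta)=(n^\circ,m^\circ)$, entire in $\zeta$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $M^\circ e^{i\zeta y\sigma_3/2}$ solves \eqref{zs} with potential $Q^\circ(\tau,\cdot)$, and $\det M^\circ=a_0$.
\item $M^\circ$ is bounded for $\Im\zeta\geq0$. If $\kappa=1$, then $|m_2^\circ|\geq1$ there.
\item $M^\circ$ satisfies \eqref{jump} with $(a,b)=(a_0,b_0e^{-i\tau s^2})$.
\item $m_2^\circ$ satisfies \eqref{m2eq} with $Q^\circ$ in place of $q$.
\end{enumerate}
\end{Lem}

\begin{Prop}\label{limit}
Fix $\tau>0$. Let $Q_k\in L^2(\R)$ be a sequence that is bounded in $L^2_{\mathrm{loc}}(\R)$, with matrices $M_k$ and scattering data $(a_k,b_k)$. Suppose that $a_k\to a_0\neq0$ locally uniformly in $\C^+$, and that
\[
(a_k(s),b_k(s))\to(a_0,b_0e^{-i\tau s^2})\quad\text{in measure on }\R .
\]
Then, along a subsequence and for some constant $c$ with $|c|=1$,
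\[
Q_k\rightharpoonup\ov c^{\,2}Q^\circ(\tau,\cdot)\ \text{ in }L^2_{\mathrm{loc}}(\R),\qquad M_k\to\diag(\ov c,c)\,M^\circ(\tau,\cdot,\cdot)\ \text{ locally uniformly on }\R\times\C^+ .
\]
\end{Prop}

\begin{proof}
\emph{Step 1: compactness.} By Lemma \ref{hardy}, the matrices $M_k$ are locally bounded on $\R\times\C^+$. They are analytic in $\zeta$ and, by \eqref{zs}, locally equicontinuous in $y$. Pass to a subsequence along which $Q_k\rightharpoonup Q$ in $L^2_{\mathrm{loc}}$ and $M_k\to M$ locally uniformly. Taking limits in the integrated form of \eqref{zs}, we see that $Me^{i\zeta y\sigma_3/2}$ solves \eqref{zs} with potential $Q$. Also $\det M=a_0$.

\emph{Step 2: the jump relation survives.} Fix $y$. The sequence $\widetilde M_k/(\zeta+i)$ is bounded in $H^2(\C^+)$ and converges pointwise, so it converges weakly. Thus $M/(\zeta+i)\in H^2(\C^+)$, and the boundary values of $\widetilde M_k$ converge weakly in $L^2(\PP)$. Write \eqref{jump} as
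\[
a_k\widetilde M_k^\#=\widetilde M_kJ_k\quad(\kappa=-1),\qquad\qquad\widetilde M_k^\#=\widetilde M_kJ_k/\ov{a_k}\quad(\kappa=1).
\]
In both cases the coefficients have entries bounded by $1$ and converge in measure. So we may pass to the weak limit. Therefore $M$ satisfies the same relation \eqref{jump} as $M^\circ$.

\emph{Step 3: Liouville's theorem.} Define $E=M(M^\circ)^{-1}$ in $\C^+$, and extend it to $\C^-$ by $E=M^\#((M^\circ)^\#)^{-1}$. By Step 2, the two boundary values agree. The matrix $(M^\circ)^{-1}$ is bounded in $\C^+$, so $E/(\zeta\pm i)\in H^2(\C^\pm)$. Hence $(E(\zeta)-E(i))/(\zeta-i)$ belongs to both $H^2(\C^+)$ and $H^2(\C^-)$, with the same boundary values. It must vanish. We conclude that $M=C(y)M^\circ$, where $C$ does not depend on $\zeta$, $C^\#=C$ and $\det C=1$.

\emph{Step 4: the factor $C$ is a constant phase.} The matrix $C$ is locally absolutely continuous. Comparing the two differential equations gives
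\[
U=C'C^{-1}+CU^\circ C^{-1}.
\]
The coefficient of $\zeta$ shows that $C$ commutes with $\sigma_3$, so $C$ is diagonal. The diagonal part of the identity then gives $C'=0$. Thus $C=\diag(\ov c,c)$ with $|c|=1$, and the off-diagonal part gives $Q=\ov c^{\,2}Q^\circ$.
\end{proof}

\section{The radiation and the velocities: proof of Theorem \ref{main} (a), (c) and \eqref{slow}}\label{radiation}

For $t>0$ and $\xi\in\R$, define
\begin{equation}\label{zoom}
Q_{t,\xi}(\tau,y)=\sqrt t\,e^{-i\xi x+i\xi^2\tau t}q(\tau t,x)=\frac{e^{iy^2/4\tau}}{\sqrt\tau}F_{\tau t}\Big(\xi+\frac y{2\tau\sqrt t}\Big),\qquad x=2\xi\tau t+\sqrt t\,y .
\end{equation}
By Galilean and scaling invariance, $Q_{t,\xi}$ solves \eqref{nls} in the variables $(\tau,y)$. A change of variables in \eqref{krein} shows that its function $m_2$ at $(\tau,y,\zeta)$ equals $m_2(\tau t,x,\xi+\zeta/\sqrt t)$. By Lemma \ref{flow}(a), its scattering data at time $\tau$ are
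\[
a(\xi+s/\sqrt t),\qquad b(\xi+s/\sqrt t)\,e^{-i\tau s^2}.
\]
Call $\xi$ \emph{regular} if $a$ has a nonzero nontangential limit $a(\xi)$, and both $a$ and $b$ are approximately continuous at $\xi$. Almost every $\xi$ is regular. At a regular point, these data satisfy the hypotheses of Proposition \ref{limit} as $t\to\infty$, with $(a_0,b_0)=(a(\xi),b(\xi))$.

Now set
\[
G_t(\xi)=\int_0^1F_t\Big(\xi+\frac y{2\sqrt t}\Big)dy,\qquad h_t=\rho\,\frac{G_t}{|G_t|},
\]
with $h_t=\rho$ where $G_t=0$.

\begin{Lem}\label{inmeasure}
As $t\to\infty$, we have $|G_t|\to\rho$ in measure, and \eqref{slow} holds. If $\kappa=1$, then Theorem \ref{main}\ref{mc} holds.
\end{Lem}

\begin{proof}
Fix $s$, and let
\begin{align*}
\mathcal E_t(\xi)&=\big||G_t(\xi)|-\rho(\xi)\big|+|G_t(\xi+s/\sqrt t)-G_t(\xi)|,\\
\mathcal N_t(\xi)&=\int|Q_{t,\xi}(1,y)|^2\frac{dy}{1+y^2}.
\end{align*}
Suppose that $\xi$ is regular, $t_k\to\infty$, and $\mathcal N_{t_k}(\xi)$ is bounded. By Proposition \ref{limit} and \eqref{zoom}, along a subsequence the functions $y\mapsto F_{t_k}(\xi+y/2\sqrt{t_k})$ converge weakly in $L^2_{\mathrm{loc}}$ to the constant $\ov c^{\,2}\rho(\xi)$. So $\mathcal E_{t_k}(\xi)\to0$ along that subsequence. This proves that, for each $K$,
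\[
\mathcal E_t\,1_{\{\mathcal N_t\leq K\}}\to0\quad\text{almost everywhere.}
\]
On the other hand, $\int\mathcal N_t\,d\xi=\pi\|F_t\|_2^2$. So $|\{\mathcal N_t>K\}|\leq\pi\|q_0\|_2^2/2K$, and $\mathcal E_t\to0$ in measure.

It follows that $h_t-G_t\to0$ and $h_t(\cdot+s/\sqrt t)-h_t\to0$ in measure. Since $|h_t|=\rho$ and translation is continuous in $L^2$, we obtain \eqref{slow}.

Let $\kappa=1$. Along the same subsequences, $P_{t_k}(\xi)\to c\,m_2^\circ(1,0,i)\neq0$. Define
\[
W=\rho\;m_2^\circ(1,0,i)\big/\,\ov{m_2^\circ(1,0,i)} .
\]
This is a measurable function of $(a(\xi),b(\xi))$, by the construction in Appendix \ref{app}. We may add the term $|G_t-W\ov{P_t}/P_t|$ to $\mathcal E_t$ and argue as before. Dominated convergence then gives \ref{mc}.
\end{proof}

Let $\varphi$ be real, bounded and continuous. Then \eqref{slow} also holds for $\varphi h_t$. Averaging over translations, we get
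\[
\int F_t\,\varphi\ov{h_t}=\int G_t\,\varphi\ov{h_t}+o(1)=\int\varphi\rho\,|G_t|+o(1)\to\int\varphi\rho^2 .
\]
In the last step we used that $|G_t|$ is bounded in $L^2$ and converges in measure, hence weakly. Therefore
\begin{equation}\label{defect}
2\int\varphi|F_t-h_t|^2=2\int\varphi|F_t|^2-2\int\varphi\rho^2+o(1).
\end{equation}
Take $\varphi=1$. By \eqref{trace}, $2\|F_t-h_t\|_2^2\to\mus(\R)$. If $\kappa=1$, this limit is zero by Lemma \ref{outer}, and \ref{ma} follows.

For $\kappa=-1$, in view of \eqref{defect}, it remains to prove that $2|F_t|^2d\xi\to\mu$. These measures all have the same total mass. So it suffices to prove the next lemma, which also applies to the reflected solution $q(t,-x)$.

\begin{Lem}\label{velocity}
If $\kappa=-1$, then $\displaystyle\liminf_{t\to\infty}\int_{2t\xi}^\infty|q(t,x)|^2dx\geq\mu((\xi,\infty))$ for every $\xi$.
\end{Lem}

\begin{proof}
Fix $\xi_0>\xi$ and $x_0\in\R$. Put $x=x_0+2t\xi_0$, $\theta=t(2\xi_0z-z^2)$ and
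\[
K_t(z)=n_1(t,x,z)\,m_2(0,x_0,z)-e^{-i\theta}m_1(t,x,z)\,n_2(0,x_0,z).
\]
In the quadrant $\Omega=\{\Re z>\xi_0,\ \Im z>0\}$ we have $|e^{-i\theta}|=e^{-2t(\Re z-\xi_0)\Im z}\leq1$. Hence $|K_t|\leq2$ there. We claim that for each compact set $X\subset\{\Re z>\xi_0,\ \Im z\geq0\}$,
\begin{equation}\label{divide}
|K_t(z)|\leq e^{C\Im z}|a(z)|,\qquad z\in X\cap\Omega,
\end{equation}
where $C$ depends only on $X$, $\xi_0$ and an upper bound for $\|q_0\|_2$.

By approximation, we may assume that $q$ is a Schwartz solution. Let $T$ be the transfer matrix of the pair \eqref{lax} from $(0,x_0)$ to $(t,x)$. It is entire in $z$ and unitary for real $z$. It satisfies $\Psi(t,x)\adj\Psi(0,x_0)=aT$, and the upper left entry of this identity reads
\[
K_t=aH,\qquad H=e^{-i\theta/2}T_{11}.
\]
Since $|H|\leq1$ on $\R$, the function $\log^+|H|$, extended by zero to $\C^-$, is subharmonic. In $\Omega$ it is at most $\log2-\log|a|$. By \eqref{lines} and \eqref{trace}, it is therefore bounded in $L^1_{\mathrm{loc}}(\{\Re z>\xi_0\})$ in terms of $\|q_0\|_2$. The sub-mean value inequality turns this into a local upper bound. The maximum principle in half-discs centered on $(\xi_0,\infty)$ then gives $\log^+|H|\leq C\Im z$ on $X$. This proves \eqref{divide}.

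Now let $\cB_t=n_1(t,x,\cdot)\,m_2(0,x_0,\cdot)$. By \eqref{trace},
\[
\mass(\cB_t)=\int_x^\infty|q(t)|^2+\int_{-\infty}^{x_0}|q_0|^2 .
\]
Choose $t_k\to\infty$ along which $\mass(\cB_{t_k})$ tends to its lower limit and $\cB_{t_k}\to\cB$ locally uniformly. Then $\mass(\cB)\leq\liminf\mass(\cB_t)<\infty$. Moreover $K_{t_k}\to\cB$ in $\Omega$, so $\cB$ satisfies \eqref{divide}.

It follows that every zero of $a$ in $\Omega$ is a zero of $\cB$ of at least the same multiplicity. Letting $\Im z\to0$, we also find that $\beta_\cB\geq\beta_a$ on $(\xi_0,\infty)$. Thus $\mass(\cB)\geq\mu((\xi_0,\infty))$. Since $x>2t\xi$ for large $t$, we obtain
\[
\liminf_{t\to\infty}\int_{2t\xi}^\infty|q(t)|^2\geq\mu((\xi_0,\infty))-\int_{-\infty}^{x_0}|q_0|^2 .
\]
Let $x_0\to-\infty$ and $\xi_0\downarrow\xi$.
\end{proof}

\section{The logarithmic phase: proof of \eqref{loglaw}}\label{phase}

Fix $\tau_0>1$ and a sequence $t_k\to\infty$. By dominated convergence, it suffices to find a subsequence along which $h_{\tau_0t_k}-\tau_0^{-i\nu}h_{t_k}\to0$ almost everywhere. For $L\in\mathbb N$, put
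\[
e_{k,L}(\tau,\xi)=\int_{-L}^L\Big|F_{\tau t_k}\Big(\xi+\frac y{2\tau\sqrt{t_k}}\Big)-h_{\tau t_k}(\xi)\Big|^2dy .
\]
Let $X\subset\R$ be compact with $\mus(X)=0$. Small closed neighborhoods of $X$ have small $\mus$-measure. So Theorem \ref{main}\ref{ma} and \eqref{slow} give $\int_Xe_{k,L}(\tau,\xi)\,d\xi\to0$ for each $\tau$. These integrals are bounded uniformly in $\tau$ and $k$, so they also tend to $0$ in $L^1([1,\tau_0])$.

Countably many such sets $X$ cover almost all of $\R$. By a diagonal argument, we pass to a subsequence such that the following holds for almost every $\xi$ and every $L$:
\[
e_{k,L}(\cdot,\xi)\to0\quad\text{in }L^1([1,\tau_0]),\text{ at almost every }\tau,\text{ and at }\tau=1,\tau_0 .
\]
Fix such a point $\xi$ which is regular and has $\rho(\xi)>0$. Call $\tau$ \emph{admissible} if $e_{k,L}(\tau,\xi)\to0$ for all $L$. Write
\[
h_{\tau t_k}(\xi)=\rho(\xi)\,\tau^{-i\nu(\xi)}\omega_k(\tau),\qquad|\omega_k|=1 .
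\]
We must show that $\omega_k(\tau_0)-\omega_k(1)\to0$.

Let $Q_k=Q_{t_k,\xi}$. By \eqref{zoom}, $Q_k-\omega_kQ^\circ\to0$ in $L^2_{\mathrm{loc}}([1,\tau_0]\times\R)$. The same holds in $L^2_{\mathrm{loc}}(\R)$ at each admissible $\tau$. Let $g_k,f_k$ and $g^\circ,f^\circ$ be the functions appearing in Lemma \ref{flow}, for $Q_k$ and for the model, at $\zeta=i$.

Fix an admissible $\tau$. Along any subsequence given by Proposition \ref{limit}, we must have $\omega_k(\tau)\to\ov c^{\,2}$. Hence, along the whole sequence and locally uniformly in $y$,
\begin{equation}\label{gf}
\omega_k^{-\kappa}g_k\to g^\circ,\qquad\omega_k^{-\kappa-2}f_k\to f^\circ .
\end{equation}
The function $g^\circ(\tau,\cdot)$ is real analytic and not identically zero. So we may choose a nonzero $\chi_0\geq0$ in $C_c^\infty(\R)$ and define
\[
\chi=\chi_0\,\ov{g^\circ}\Big/\int\chi_0|g^\circ|^2dy,\qquad\text{so that}\qquad\int g^\circ\chi\,dy=1\ \text{ for all }\tau .
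\]
By Lemma \ref{model}(a) and (d), the model satisfies \eqref{weak}. For the model and this $\chi$, the inner integral on the right of \eqref{weak} therefore vanishes for every $\tau$.

Now apply \eqref{weak} to $Q_k$ on $[1,\tau_0]$. Since $|g_k|,|f_k|\leq1$, replacing $Q_k$ by $\omega_kQ^\circ$ changes the right side by $o(1)$. After this replacement, the inner integral is bounded. By \eqref{gf}, at each admissible $\tau$ it equals $\omega_k^\kappa$ times the inner integral for the model, plus $o(1)$. So the right side tends to $0$ by dominated convergence. By \eqref{gf}, the left side is $\omega_k(\tau_0)^\kappa-\omega_k(1)^\kappa+o(1)$. This proves \eqref{loglaw} and completes the proof of Theorem \ref{main}.\qed

\section{Soliton resolution: proof of Theorem \ref{solitons}}\label{sol}

Throughout this section $\kappa=-1$. The first lemma is the familiar computation behind the Darboux transformation.

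\begin{Lem}\label{bog}
Let $p\in L^2(\R)$ and $z=\xi+i\eta\in\C^+$. Suppose that \eqref{zs} with potential $p$ has a nonzero solution $\psi$ that vanishes at $\pm\infty$. If $\|p\|_2^2\leq2\eta$, then $p(y)=\eta e^{i\xi y+i\theta}\sech(\eta(y-y_0))$ for some real $\theta$ and $y_0$.
\end{Lem}

\begin{proof}
Put $\sigma=(|\psi_1|^2-|\psi_2|^2)/|\psi|^2$ and $w=2\psi_1\ov{\psi_2}/|\psi|^2$, so that $\sigma^2+|w|^2=1$. From \eqref{zs},
\[
\eta\sigma'=|p|^2-|p-\eta w|^2,\qquad w'=(i\xi+\eta\sigma)w-2p\sigma .
\]
By constancy of the Wronskian, $\psi$ is proportional to both $e^{-izy/2}m$ and $e^{izy/2}n$. Hence $\sigma(\pm\infty)=\pm1$. Integrating the first equation gives $\|p-\eta w\|_2^2=\|p\|_2^2-2\eta$, so $p=\eta w$. The equations become $\sigma'=\eta(1-\sigma^2)$ and $w'=(i\xi-\eta\sigma)w$. Solving them gives the claim.
\end{proof}

\begin{proof}[Proof of the asymptotics]
Fix a zero $z=z_j=\xi+i\eta$, and put
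\[
p_t(y)=q(t,y+2\xi t),\qquad\psi_t(y)=e^{-izy/2}m(t,y+2\xi t,z).
\]
Then $\psi_t$ solves \eqref{zs} with potential $p_t$. By Lemma \ref{flow}(b), $|m|=|\gamma|e^{-\eta y}|n|$. So \eqref{bounds} gives
\[
|\psi_t(y)|\leq\max(1,|\gamma|)\,e^{-\eta|y|/2}.
\]
Cauchy's estimate gives $|\partial_zm|,|\partial_zn|\leq1/\eta$. Differentiating $a=\det(n,m)$ in $z$ at $y=0$, we find
\[
0<\eta|a'(z)|\leq|m|+|n|=(1+|\gamma|^{-1})\,|\psi_t(0)| .
\]

Let $\mathcal K$ be the set of weak $L^2$ limits of $p_{t_k}$ as $t_k\to\infty$, and let $p\in\mathcal K$. Along a further subsequence, $\psi_{t_k}$ converges locally uniformly. The limit is a nonzero, exponentially decaying solution of \eqref{zs} with potential $p$. Theorem \ref{main}\ref{ma} and our hypotheses give $\|p\|_2^2\leq\mu(\{\xi\})=2\eta$. By Lemma \ref{bog}, $p$ is a soliton, and $\|p\|_2^2=2\eta$.

The set $\mathcal K$ is weakly compact and lies on a sphere, so it is compact in norm. In particular, the centers $y_0$ of its elements are bounded. For each $t$, choose an element of $\mathcal K$ that maximizes $\Re\langle p_t,\cdot\rangle$, and let $S_j(t)$ be its translate by $2\xi t$. Then $S_j(t)$ has the required form, and
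\[
\Re\langle q(t),S_j(t)\rangle\to2\eta_j=\|S_j(t)\|_2^2 .
\]
Different solitons are asymptotically orthogonal, because their velocities differ. They are also asymptotically orthogonal to $\rad$, because $|\rad|=t^{-1/2}\rho(x/2t)$. Expanding the square, we get
\[
\Big\|q-\rad-\sum_{j\in J}S_j\Big\|_2^2\to\mus(\R)-2\sum_{j\in J}\eta_j=2\sum_{j\notin J}\eta_j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of genericity]
By \eqref{trace},
\[
\musi(\R)=\|q_0\|_2^2-2\|\rho\|_2^2-2\sum\eta_j .
\]
The quantity $\|\rho\|_2^2$ is lower semicontinuous in $q_0$ by Lemma \ref{boundary} and Fatou's lemma. So is $\sum\eta_j$, by Hurwitz's theorem. Hence $\musi(\R)$ is upper semicontinuous. It vanishes for compactly supported $q_0$, since $a$ is then entire. Thus $\{\musi=0\}$ is a dense $G_\delta$.

For a compact set $X\subset\C^+$, consider the data whose zeros in $X$ are simple and have distinct real parts. This set is open. By Baire's theorem, it remains to show that it is dense. Let $q_0$ be supported in a compact subset of $(-\infty,x)$, and let $p\in C_c^\infty((x,\infty))$. From $a=\det(n,m)$ at the point $x$, we get
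\[
a(z;q_0+\epsilon p)=a(z;q_0)+\epsilon e(z)+O(\epsilon^2),\qquad e(z)=-m_1(x,z;q_0)\int\ov{p(y)}\,e^{iz(y-x)}dy .
\]
At a zero of $a(\cdot\,;q_0)$ we have $m_1(x,z;q_0)\neq0$. Distinct exponentials are linearly independent, so we can prescribe $e$ freely at the finitely many zeros in $X$. A small perturbation with all $e(z_j)\neq0$ splits these zeros into simple ones. A second perturbation moves each simple zero by $-\epsilon e(z_j)/a'(z_j)+O(\epsilon^2)$, and so it can separate the real parts.
\end{proof}

\section{Failure of the classical phase: proof of Proposition \ref{sharp}}\label{failure}

Let $\kappa=1$, and indicate the initial datum $p$ by a superscript. Put $Z_t(p)=t^{i\nu^p}F_t^p$. For fixed $t$, this is a continuous map from $L^2$ to $L^2$, by Lemma \ref{boundary}. If the classical asymptotics hold for $p$, then $|\alpha|=\rho$ by Corollary \ref{cor}, so $Z_t(p)$ converges. In that case $p$ belongs to one of the closed sets
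\[
\mathcal A_T=\big\{p:\ \|Z_t(p)-Z_T(p)\|_2\leq\tfrac1{10}\|F_T^p\|_2\ \text{ for all }t\geq T\big\},\qquad T\in\mathbb N .
\]
We show that these sets have empty interior.

Suppose instead that $\mathcal A_T$ contains a neighborhood of some nonzero $p\in C_c^\infty(\R)$. Let $\ell=\|F_T^p\|_2$ and $p_y=p+\epsilon p(\cdot-y)$. Fix $\epsilon\in(0,\frac1{10})$ so small that, for all $y$, we have $p_y\in\mathcal A_T$ and $\|Z_T(p_y)-Z_T(p)\|_2\leq\ell/10$. Then
\[
\|Z_t(p_y)-Z_t(p)\|_2\leq\tfrac4{10}\ell\qquad\text{for all }t\geq T .
\]

Fix $t$ and let $y\to\infty$. The sum of the solutions with data $p$ and $\epsilon p(\cdot-y)$ solves \eqref{nls} up to an error that tends to $0$ in $L^\infty([0,t];L^2)$. All the solutions involved are uniformly bounded, by conservation of mass and energy. So Gronwall's inequality gives $\|F_t^{p_y}-F_t^p\|_2\to\epsilon\ell$. Consequently,
\begin{equation}\label{close}
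\limsup_{y\to\infty}\big\|\big(t^{i(\nu^{p_y}-\nu^p)}-1\big)F_t^p\big\|_2\leq\ell/2\qquad\text{for all }t\geq T .
\end{equation}

Let $(a,b)$ and $(a_1,b_1)$ be the scattering data of $p$ and $\epsilon p$. For large $y$, evaluate $\det M$ between the two bumps. This shows that the $a$-function of $p_y$ is $aa_1+b\ov{b_1}e^{i\lambda y}$. Hence
\[
\nu^{p_y}-\nu^p=\tfrac1\pi\log|a_1+re^{i\lambda y}|,\qquad r=b\ov{b_1}/a .
\]
The functions $b$ and $b_1$ are entire, and they are not identically zero by \eqref{trace} and Lemma \ref{outer}. So $0<|r|<|a_1|$ almost everywhere. Averaging over the fast variable $\lambda y$, we see that the square of the norm in \eqref{close} tends, as $y\to\infty$, to
\[
2\ell^2-2\Re\int\Lambda_t\,|F_t^p|^2d\lambda,\qquad\Lambda_t=\frac1{2\pi}\int_0^{2\pi}\exp\Big(\frac{i\log t}\pi\log|a_1+re^{i\phi}|\Big)d\phi .
\]
For almost every $\lambda$, the function $\phi\mapsto\log|a_1+re^{i\phi}|$ is real analytic and nonconstant. So $\Lambda_t\to0$ almost everywhere as $t\to\infty$, by the Riemann--Lebesgue lemma. Also $|F_t^p|^2$ converges in $L^1$ by Corollary \ref{cor}. The displayed limit therefore tends to $2\ell^2$, which contradicts \eqref{close}.\qed

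\appendix

\section{Parabolic cylinder functions: proof of Lemma \ref{model}}\label{app}

If $\nu=0$, take $M^\circ=\diag(1,a_0)$. Now assume $\nu\neq0$, and note that $\nu=2\kappa\rho^2$. Let $D_p$ be the parabolic cylinder function, and put $H_p(w)=e^{w^2/4}D_p(w)$. We use the following facts from \cite[\S\S16.5--16.61]{WW}. First,
\[
H_p''-wH_p'+pH_p=0,\qquad H_p'=pH_{p-1}.
\]
Second, as $|w|\to\infty$,
\[
H_p(w)=\begin{cases}w^p(1+O(w^{-2})),&|\arg w|\leq\pi/2,\\[2pt]
w^p(1+O(w^{-2}))+O\big(|e^{w^2/2}w^{-p-1}|\big),&\pi/2\leq\arg w\leq3\pi/4 .\end{cases}
\]
Define $\mathsf g(u)=e^{\pi\nu/4}H_{-i\nu}(\sqrt2e^{3\pi i/4}u)$. Then
\begin{equation}\label{gode}
\mathsf g''=-2iu\,\mathsf g'+2\nu\,\mathsf g .
\end{equation}
The half-plane $\Im u\leq0$ corresponds to $-\pi/4\leq\arg w\leq3\pi/4$. So $\mathsf g$ and $\mathsf g'$ are bounded there. Along horizontal lines in this half-plane, $|\mathsf g|\to1$ and $\mathsf g'\to0$ as $\Re u\to-\infty$. Along the real axis, $|\mathsf g|\to e^{\pi\nu}=|a_0|$ as $u\to+\infty$.

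First let $\tau=1$. Put $\tilde{\mathsf g}(u)=\ov{\mathsf g(-\ov u)}$ and $u=y/2-\zeta$, and define
\[
m=\begin{pmatrix}\frac\kappa{2\rho}e^{iy^2/4}\,\mathsf g'(u)\\[3pt]\mathsf g(u)\end{pmatrix},\qquad n=\begin{pmatrix}\tilde{\mathsf g}(u)\\[3pt]\frac1{2\rho}e^{-iy^2/4}\,\tilde{\mathsf g}'(u)\end{pmatrix}.
\]
By \eqref{gode}, $e^{-i\zeta y/2}m$ and $e^{i\zeta y/2}n$ solve \eqref{zs} with potential $\rho e^{iy^2/4}$. The vectors $m$ and $n$ are bounded for $\Im\zeta\geq0$. The behavior of $\mathsf g$ at $-\infty$ gives \eqref{mono}. In particular, \eqref{unit} holds for real $\zeta$, and $|m_2|\geq1$ for $\Im\zeta\geq0$ when $\kappa=1$.

The determinant $\det(n,m)$ depends only on $u$ and is independent of $y$. So it is a constant $a_*$. Letting $u\to+\infty$, we find $|a_*|=|a_0|$.

For real $\zeta=s$, the Wronskian $e^{-isy}(m_1\ov{n_1}-\kappa m_2\ov{n_2})$ is also independent of $y$. Since $y^2/4-sy=u^2-s^2$, it equals $e^{-is^2}$ times a function of $u$. That function must be a constant $b_*$. The algebra leading to \eqref{jump} applies, and it gives $|b_*|=|b_0|\neq0$.

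Choose unimodular constants with $\omega_1\omega_2a_*=a_0$ and $\omega_1\ov{\omega_2}b_*=b_0$. Note that $\omega_1^2=a_0b_0/a_*b_*$ depends continuously on $(a_0,b_0)$. Set $M^\circ(1,y,\zeta)=(\omega_2n,\omega_1m)$, and for general $\tau$ set
\[
M^\circ(\tau,y,\zeta)=\diag(\tau^{-i\nu/2},\tau^{i\nu/2})\,M^\circ(1,y/\sqrt\tau,\sqrt\tau\,\zeta).
\]
Properties (a)--(c) follow by scaling. For (d), we have $m_2^\circ=\omega_1\tau^{i\nu/2}\mathsf g(u)$ with $u=(y-2\tau\zeta)/2\sqrt\tau$. By \eqref{gode},
\[
(\partial_\tau+2\zeta\partial_y+i\partial_y^2)\,m_2^\circ=\frac{\omega_1\tau^{i\nu/2}}\tau\Big(\frac{i\nu}2\mathsf g-\frac u2\mathsf g'+\frac i4\mathsf g''\Big)=\frac{i\nu}\tau\,m_2^\circ=2i\kappa|Q^\circ|^2m_2^\circ .
\]
This completes the proof.\qed

\end{document}
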